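\documentclass[a4paper,12pt]{article}
\usepackage[top=1in,left=1in,right=1in,bottom=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\rd}{{\mathbb{R}^d}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cV}{\textup{(\textbf{V})}}
\newcommand{\cT}{\textup{(\textbf{T})}}
\newcommand{\cTp}{\textup{(\textbf{T}$'$)}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{Two-sided estimates for the transition density of a stable-like process with a general spectral measure and a non-dominated drift}
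\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $\nu$ be an $\alpha$-stable L\'evy measure on $\rd$, $\alpha\in(0,2)$, whose spectral measure may be singular but is not carried by a closed hemisphere. Let $X$ be a Markov process whose jump kernel is comparable with $\nu$. The kernel need not be regular or symmetric, and the drift need not be dominated by the jumps. We prove that the transition density of $X$ obeys two-sided estimates of stable type if and only if $X$ distorts the Lebesgue measure by a bounded factor and, with probability at least $3/4$, lies within distance $Ct^{1/\alpha}$ of a deterministic flow.

This proves the conjecture of Kassmann, Kim and Kumagai on heat kernels of symmetric jump processes for every non-degenerate stable measure. It also gives two-sided estimates for divergence-free drifts of any size in the critical space $\dot B^{1-\alpha}_{\infty,\infty}$, and for operators with H\"older coefficients and an arbitrary symmetric non-degenerate spectral measure.
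\end{abstract}

\section{Introduction}\label{s1}

Let $\alpha\in(0,2)$, let $\sigma$ be a probability measure on the unit sphere of $\rd$, and consider the $\alpha$-stable L\'evy measure
\begin{equation}\label{nu}
\nu(A)=\int\!\!\int_0^\infty \1_A(\rho\theta)\,\frac{d\rho}{\rho^{1+\alpha}}\,\sigma(d\theta).
\end{equation}
For the uniform spectral measure $\sigma$, the corresponding generator is a multiple of $-(-\Delta)^{\alpha/2}$. Knopova and Kulik \cite{KK18} studied its perturbation $-a(x)(-\Delta)^{\alpha/2}+(b(x),\nabla)$. For H\"older continuous $a$ and Lipschitz continuous $b$ they showed that, on bounded time intervals, the transition density satisfies
\begin{equation}\label{KK}
p_t(x,y)\asymp \frac{t}{\big(t^{1/\alpha}+|y-\chi_t(x)|\big)^{d+\alpha}},
\end{equation}
where $\chi_t$ is the flow of $b$. The flow cannot be omitted when $\alpha<1$, because the gradient term is then of higher order than the jump term.

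The parametrix proof of \eqref{KK}, like its later extensions, needs two things. The coefficients must become nearly constant on small scales, and there must be an explicit majorant which reproduces itself under convolution. The first requirement fails for measurable coefficients and for drifts of critical regularity. The second is the obstacle for a general $\sigma$, since the decay of a stable density can depend on the direction in a very irregular way.

In this paper we determine exactly when estimates of the type \eqref{KK} hold. We consider an arbitrary Markov process whose jump kernel is comparable with $\nu$. Two-sided estimates obviously force it to have two properties: it nearly preserves the Lebesgue measure, and at time $t$ it is likely to be within distance $Ct^{1/\alpha}$ of the flow. Our main result is that \emph{these two properties are also sufficient}. It has three consequences.
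\begin{itemize}
\item A symmetric jump process whose kernel is comparable with that of a non-degenerate stable process has a comparable heat kernel. This was conjectured in \cite{KKK22}.
\item The estimate \eqref{KK}, with a mollified flow, holds for the fractional Laplacian with a divergence-free drift of critical regularity and arbitrary size. This covers $C^{1-\alpha}$ for $\alpha<1$ and $BMO$ for $\alpha=1$.
\item For H\"older coefficients, two-sided estimates hold with no regularity assumption on the spectral measure, also when the drift is not dominated.
\end{itemize}

Our method is not perturbative. We expand the transition kernel over the large jumps, and estimate each term as an operator while the times and the values of the jumps are kept fixed. A fixed jump acts as a translation, so the singularity of $\nu$ does no harm.

Section~\ref{s2} states the results and compares them with earlier work. The upper and the lower bound of the main theorem are proved in Sections~\ref{s3} and~\ref{s4}. Section~\ref{s5} puts the bounds in explicit form. Sections~\ref{s6} and~\ref{s7} contain the three applications. An auxiliary statement on convolution powers is proved in the Appendix.

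\section{The main results: setting, statements, and discussion}\label{s2}

\subsection{Notation and preliminaries}

We write $B(x,r)$ for a ball, $|A|$ for the Lebesgue measure of a set, and put $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\delta_zf(x)=f(x+z)-f(x)$. The constants $c,C>0$, and those implied by $\asymp$, depend only on $d$, $\alpha$, $\sigma$ and the constants in the hypotheses. A kernel $P$ acts on functions as $Pf$ and on measures as $\pi P$.

We always assume that $\sigma$ is not carried by a closed hemisphere:
\begin{equation}\label{N}
\sigma\{\theta:(\theta,e)>0\}>0\quad\text{for every } e\neq0 .
\end{equation}
For symmetric $\sigma$ this is the usual non-degeneracy: the support of $\sigma$ spans $\rd$.

Fix $T\in(0,\infty]$ and $K\geq1$. All times belong to $[0,T)$, and all scales $r$ to $(0,T^{1/\alpha})$.

\begin{dfn}
A \emph{$\nu$-like process} is a conservative strong Markov family $(X_t,\P_{s,x})$ in $\rd$ whose jump measure has the compensator
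\[
k(t,X_{t-},z)\,\nu(dz)\,dt,\qquad K^{-1}\leq k\leq K,
\]
with a Borel function $k$. The paths are c\`adl\`ag, the filtration is right-continuous, and the transition function $P_{s,t}(x,dy)$ is Borel. A Borel set of zero Lebesgue measure may be removed from the state space.
\end{dfn}

The definition says nothing about the drift, and $X$ need not be a semimartingale. The drift enters through its approximations on different scales.

\begin{dfn}
A \emph{drift family} is a family of locally bounded Borel vector fields $b_r(t,x)$ such that
\begin{equation}\label{F}
|b_r(t,x)-b_r(t,y)|\leq Kr^{-\alpha}|x-y|,\qquad |b_r-b_{r'}|\leq Kr^{1-\alpha}\quad\text{for } r/2\leq r'\leq r .
\end{equation}
We denote by $\chi^r_{s,t}(x)$ the value at time $t$ of the integral curve of $b_r$ which passes through $x$ at time $s$. For $s<t$ we put
\[
\omega_{s,t}(x)=\chi^r_{s,t}(x),\qquad r=(t-s)^{1/\alpha}.
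\]
\end{dfn}

Let $s<t$ and $r=(t-s)^{1/\alpha}$. Given times $\bs=(s_1,\dots,s_n)$ with $s<s_1<\dots<s_n<t$ and vectors $\bz=(z_1,\dots,z_n)$, consider a particle which starts from $x$ at time $s$, moves along $b_r$, and is displaced by $z_i$ at time $s_i$. Let $\Xi^{\bs,\bz}(x)$ be its position at time $t$. For $\lambda>0$ define the \emph{compound kernel}
\begin{equation}\label{G}
G^\lambda_{s,t}(x,y)=\frac1{r^d}\sum_{n\geq0}\lambda^n\!\!\int\limits_{s<s_1<\dots<s_n<t}\ \int\limits_{|z_1|,\dots,|z_n|>r}\!\!\exp\Big(-\frac{|y-\Xi^{\bs,\bz}(x)|}{\lambda r}\Big)\,\nu^{\otimes n}(d\bz)\,d\bs .
\end{equation}
For $n=0$ there is no integration, and $\Xi=\omega_{s,t}$.

Finally, let $\mu$ be the probability measure obtained from \eqref{nu} when $\rho^{-1-\alpha}$ is replaced by $\alpha(1+\rho)^{-1-\alpha}$.

\subsection{The main results}

We use two conditions, one on volume and one on tightness. Each is required for all $s<t$.

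\medskip
\noindent\cV\quad $K^{-1}|A|\leq\displaystyle\int_\rd P_{s,t}(x,A)\,dx\leq K|A|$ for every Borel set $A$.

\medskip
\noindent\cT\quad $\P_{s,x}\big(|X_t-\omega_{s,t}(x)|>K(t-s)^{1/\alpha}\big)\leq 1/4$ for a.e.\ $x$.

\begin{thm}\label{t1}
For a $\nu$-like process and a drift family, the following are equivalent.
\begin{enumerate}
\item Conditions \cV\ and \cT\ hold, possibly with a larger $K$.
\item There exists $\lambda\geq1$ such that, for all $s<t$, the measure $dx\,P_{s,t}(x,dy)$ has a density $p_{s,t}(x,y)$ with
\begin{equation}\label{main}
\lambda^{-1}G^{1/\lambda}_{s,t}(x,y)\leq p_{s,t}(x,y)\leq\lambda\,G^{\lambda}_{s,t}(x,y).
\end{equation}
\end{enumerate}
In the implication $1\Rightarrow2$, the constant $\lambda$ depends only on $\nu$ and $K$.
\end{thm}

Estimates for densities are understood for a.e.\ $(x,y)$. If $P_{s,t}(x,\cdot)$ is weakly continuous in $x$, then \eqref{main} holds for every $x$ and a.e.\ $y$, because $G^\lambda_{s,t}$ is continuous.

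As in Gaussian estimates, the two sides of \eqref{main} have the same form and different constants. In two principal cases they are comparable and explicit.

\begin{thm}\label{t2}
Let $\lambda>0$ and $r=(t-s)^{1/\alpha}$. The following relations hold, with constants which also depend on $\lambda$.
\begin{enumerate}
\item If the fields $b_r$ do not depend on $x$, then
\[
G^\lambda_{s,t}(x,y)\asymp r^{-d}\,\mu^{*d}\Big(B\Big(\frac{y-\omega_{s,t}(x)}{r},1\Big)\Big).
\]
\item If $\sigma$ is comparable with the surface measure, then for every drift family
\begin{equation}\label{iso}
G^\lambda_{s,t}(x,y)\asymp\frac{t-s}{\big((t-s)^{1/\alpha}+|y-\omega_{s,t}(x)|\big)^{d+\alpha}}.
\end{equation}
\end{enumerate}
\end{thm}

In the remaining three theorems $\nu$ is symmetric. We denote by $Z$ the symmetric stable process with L\'evy measure $\nu$, and by $g_t$ the density of $Z_t$. The first application concerns symmetric processes with measurable coefficients.

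\begin{thm}\label{t3}
Let $k$ be a Borel function with $K^{-1}\leq k\leq K$ and $k(x,z)=k(x+z,-z)$. The heat kernel of the Dirichlet form
\[
\cE(f,f)=\frac12\iint(\delta_zf(x))^2\,k(x,z)\,\nu(dz)\,dx,\qquad f\in H^{\alpha/2}(\rd),
\]
satisfies $p_t(x,y)\asymp g_t(y-x)$ for all $t>0$.
\end{thm}

Next we consider critical drifts. Let $\varphi_r$ be the centred Gaussian density with covariance $r^2I$. For a vector field $b$ put
\begin{equation}\label{br}
b_r(t,\cdot)=b(t,\cdot)*\varphi_r,\qquad [b]=\sup_{t,r}\,r^\alpha\|\nabla b_r(t,\cdot)\|_\infty .
\end{equation}
For $T=\infty$, $[b]$ is the scale-invariant seminorm of $L^\infty_t\dot B^{1-\alpha}_{\infty,\infty}$. It is dominated by the $C^{1-\alpha}$ seminorm if $\alpha<1$, and by the $BMO$ seminorm if $\alpha=1$.

\begin{thm}\label{t4}
Let $b(t,x)$ be Borel and bounded together with its $x$-derivatives of each order. Assume that $\operatorname{div}b=0$ and $[b]<\infty$. Then the solution of
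\[
dX_t=b(t,X_t)\,dt+dZ_t
\]
satisfies \eqref{main} with the drift family \eqref{br}. For rotationally invariant $Z$, its density is comparable with the right-hand side of \eqref{iso}. Moreover, for some $\beta>0$ and all bounded Borel $f$,
\begin{equation}\label{hol}
|P_{s,t}f(x)-P_{s,t}f(x')|\leq C\,(t-s)^{-\beta/\alpha}|x-x'|^\beta\,\|f\|_\infty .
\end{equation}
All the constants depend only on $\nu$ and an upper bound for $[b]$.
\end{thm}

The last application concerns the operator
\begin{equation}\label{L}
Lf(x)=\big(b(x),\nabla f(x)\big)+\frac12\int\big(\delta_zf(x)+\delta_{-z}f(x)\big)\,k(x,z)\,\nu(dz).
\end{equation}

\begin{thm}\label{t5}
Let $T<\infty$ and $K^{-1}\leq k(x,z)=k(x,-z)\leq K$. Let $b$ be continuous with $|b|\leq K$, and suppose that
\[
|k(x,z)-k(y,z)|\leq K|x-y|^\eta,\qquad |b(x)-b(y)|\leq K|x-y|^\gamma,
\]
where $\eta\in(0,1]$, $\gamma\in[0,1]$ and $\alpha+\gamma>1$. Then every time-homogeneous strong Markov solution of the martingale problem for $(L,C^2_\infty(\rd))$ satisfies \eqref{main} with the drift family \eqref{br}. If $\alpha\geq1$ or $b=0$, then
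\[
p_t(x,y)\asymp g_t(y-x),\qquad t\in(0,T).
\]
\end{thm}

\begin{rem}
a) Theorem~\ref{t4} is an a priori estimate: the smoothness of $b$ only serves to define $X$. Mollification does not increase $[b]$, so the bounds are uniform along smooth approximations of a rough drift. We do not study uniqueness for the limit equation.

b) A strong Markov solution in Theorem~\ref{t5} exists by Markov selection \cite[Ch.~4.5]{EK86}. If $k(x,z)$ depends on $z$ only through $z/|z|$, the solution is unique and Feller by \cite{KKS21}.

c) For singular $\sigma$, a single flow correction does not describe the density, even for a linear drift. Let $d=2$, let $\sigma$ be uniform on $\{\pm e_1,\pm e_2\}$, and take $b_r(x)=b(x)=(-x_2,x_1)$, $T=1$. A jump along $e_1$ is afterwards rotated through an angle between $0$ and $t$. For large $y$ on the bisector of this sector, the term $n=1$ in \eqref{G} gives $p_t(0,y)\geq c_t|y|^{-2-\alpha}$. Both $g_t(y)$ and $g_t(\chi_t^{-1}(y))$ are of order $|y|^{-2-2\alpha}$ there.
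\end{rem}

\subsection{Overview and discussion}

\emph{H\"older coefficients.} The estimate \eqref{KK} was extended to H\"older drifts with $\alpha+\gamma>1$ by Kulik \cite{Ku19}, and to unbounded drifts by Menozzi and Zhang \cite{MZ22}. Kernels $k(x,z)|z|^{-d-\alpha}$ without drift were treated by Chen and Zhang \cite{CZ16}. For singular $\sigma$ even the behaviour of $g_t$ is delicate \cite{PT69,W07}. Bogdan, Knopova and Sztonyk \cite{BKS20} obtained upper bounds when $\nu$ has sufficiently large local dimension. Kulczycki and Ryznar \cite{KR18} obtained two-sided bounds for diagonal systems with independent stable coordinates. Knopova, Kulik and Schilling \cite{KKS21} construct the density for very general kernels, including ones which have no common reference measure and are not covered here. They bound the remainder of the parametrix in integral and uniform norms, which does not give two-sided off-diagonal estimates.

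\emph{Symmetric processes.} For uniform $\sigma$, Theorem~\ref{t3} is due to Chen and Kumagai \cite{CK03}. For $\sigma$ carried by the coordinate axes it was proved, after the work of Xu \cite{Xu13}, by Kassmann, Kim and Kumagai \cite{KKK22}. They use the product form of $g_t$, and they conjecture the general statement.

\emph{Critical divergence-free drifts.} For diffusions, two-sided bounds go back to Osada \cite{Os87}; see \cite{FZ26} for recent work. For the fractional Laplacian, H\"older estimates were proved by Caffarelli and Vasseur \cite{CV10} for $\alpha=1$, $b\in BMO$, and by Constantin and Wu \cite{CW09} for $\alpha<1$, $b\in C^{1-\alpha}$. Upper bounds for the kernel are given in \cite{MM13,NNSW24}. Two-sided bounds for $\alpha>1$ and small drifts are given in \cite{J11}. We know of no earlier two-sided estimate for large critical drifts with $\alpha\leq1$.

\emph{Methods.} Several of our tools are known. The expansion over large jumps is Meyer's, see \cite{BGK09}, and estimates of compound type appear in \cite{KK17}. The on-diagonal bound follows Nash \cite{Na58}. The exponential weights in Section~\ref{s6} are those of Gaffney and Davies, see \cite{CKS87}. The iteration over shrinking time intervals in Lemma~\ref{ltail} is modelled on Grigor'yan \cite{Gr97}, and the use of a logarithm in Lemma~\ref{lnear} goes back to Nash and Moser \cite{Na58,Mo64}. Mollified flows come from \cite{Ku19}. Section~\ref{s7} combines the time-shifted parametrix of \cite{KK18}, the time-dependent truncation of \cite{KKS21}, and the idea of testing an arbitrary solution against a frozen kernel \cite{BP09}.

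The new point is that \cV\ can replace both symmetry and regularity. It yields the on-diagonal bound, and it turns an estimate for given $X_s$ into an estimate for given $X_t$. With estimates in both directions, every term of the expansion can be bounded from both sides.

\section{Proof of Theorem~\ref{t1}: necessity and the upper bound}\label{s3}

\subsection{Scaling and the expansion over large jumps}

The process $r^{-1}X_{s+r^\alpha t}$ is again $\nu$-like, and the fields $r^{\alpha-1}b_{\rho r}(s+r^\alpha t,rx)$, indexed by $\rho$, form a drift family. All our conditions and estimates are invariant under this change. Hence it is enough to prove each of them on the scale $r=1$. In the proofs of Sections~\ref{s3}--\ref{s5}, times belong to $[0,1]$. We write $\chi=\chi^1$, and $\bar\nu$ is the restriction of $\nu$ to $\{|z|>1\}$.

The map $\chi_{s,t}$ is bi-Lipschitz with constant $e^{K|t-s|}$. So on the interval $[0,1]$ each map $\Xi=\Xi^{\bs,\bz}$ is bi-Lipschitz with constant $e^K$. Summing \eqref{F} over dyadic scales gives $|b_1-b_\rho|\leq2K\rho^{-\alpha}$ for $\rho\leq1$. By Gronwall's inequality,
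\begin{equation}\label{flows}
|\chi_{s,t}-\chi^\rho_{s,t}|\leq C(t-s)\rho^{-\alpha};\qquad\text{in particular}\quad|\chi_{s,t}-\omega_{s,t}|\leq C .
\end{equation}
Suppose that the particle in the definition of $\Xi$ receives additional displacements $e_0,\dots,e_n$ at the ends of its $n+1$ intervals of motion, and finishes at $y$. Introducing the displacements one at a time, we get for every $i$
\begin{equation}\label{tele}
e^{-K}|e_i|-e^K\sum_{j\neq i}|e_j|\ \leq\ |y-\Xi(x)|\ \leq\ e^K\sum_j|e_j| .
\end{equation}

\begin{prop}\label{pG}
With $r=(t-s)^{1/\alpha}$ and constants depending on $\lambda$,
\[
\int G^\lambda_{s,t}(x,y)\geq c,\qquad\int\Big(1+\frac{|y-\omega_{s,t}(x)|}{r}\Big)^{\alpha/2}G^\lambda_{s,t}(x,y)\leq C,
\]
where the integrals are taken either in $x$ or in $y$.
\end{prop}

\begin{proof}
Take $s=0$, $t=1$. We have $|y-\omega_{0,1}(x)|\leq|y-\Xi(x)|+e^K\sum|z_i|$ and $\int|z|^{\alpha/2}\bar\nu(dz)<\infty$. The simplex of times has volume $1/n!$. Since $\Xi$ is bi-Lipschitz, the $n$-th term contributes at most $C^{n+1}/n!$ to the second integral. The term $n=0$ gives the first inequality.
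\end{proof}

This proves the implication $2\Rightarrow1$ of Theorem~\ref{t1}. For the converse we need more notation. Let $N^r_{s,t}$ be the event that $X$ has no jump larger than $r$ in $(s,t]$, and put
\[
\bP_s=\int\P_{s,x}\,dx,\qquad Q_{s,t}f(x)=\E_{s,x}\big[f(X_t);N^1_{s,t}\big],\qquad J^z_vf(x)=k(v,x,z)f(x+z).
\]
We decompose according to the number of jumps larger than $1$. The strong Markov property and the compensation formula give
\begin{equation}\label{dyson}
P_{s,t}=\sum_{n\geq0}\ \int\limits_{s<s_1<\dots<s_n<t}\int Q_{s,s_1}J^{z_1}_{s_1}Q_{s_1,s_2}\cdots J^{z_n}_{s_n}Q_{s_n,t}\ \bar\nu^{\otimes n}(d\bz)\,d\bs .
\end{equation}
Under \cV, the same two facts give, for $s\leq v_1<v_2\leq t$,
\begin{equation}\label{jump}
\bP_s\big((N^\rho_{v_1,v_2})^c,\,X_s\in A\big)+\bP_s\big((N^\rho_{v_1,v_2})^c,\,X_t\in A\big)\leq C(v_2-v_1)\rho^{-\alpha}|A| .
\end{equation}
Indeed, the bound for the first term is immediate. The second term is at most
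\[
K^2\int_{v_1}^{v_2}\int_{|z|>\rho}\int P_{v,t}(x+z,A)\,dx\,\nu(dz)\,dv\leq K^3(v_2-v_1)\,\nu\{|z|>\rho\}\,|A| .
\]

We shall work with an averaged form of \cT, which is easier to check in Section~\ref{s6}.

\medskip
\noindent\cTp\quad For $0<t-s\leq r^\alpha$, $\Lambda\geq0$ and $a\in\rd$,
\[
\bP_s\big(X_s\in B(a,r),\ |X_t-\chi^r_{s,t}(X_s)|\geq\Lambda r,\ N^r_{s,t}\big)\leq Cr^de^{-c\Lambda}.
\]

\begin{lem}\label{lT}
Conditions \cV\ and \cT\ imply \cTp.
\end{lem}

\begin{proof}
Let $r=1$ and $Y_v=\chi_{v,t}(X_v)$. By \cT, \eqref{flows} and \cV, there is $R$ such that, for a.e.\ $x$,
\[
\P_{s,x}\big(|Y_t-Y_v|>R\,\big|\,\mathcal F_v\big)\leq1/4
\]
at all points $v$ of the dyadic partitions of $[s,t]$. Fix one partition. Put $\tau_0=s$, and let $\tau_{j+1}$ be its first point $v>\tau_j$ with $|Y_v-Y_{\tau_j}|>2R$, or $\infty$ if there is none. On $\{\tau_j<\infty\}$,
\[
\tfrac14\geq\P_{s,x}\big(|Y_t-Y_{\tau_j}|>R\,\big|\,\mathcal F_{\tau_j}\big)\geq\tfrac34\,\P_{s,x}\big(\tau_{j+1}<\infty\,\big|\,\mathcal F_{\tau_j}\big).
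\]
Thus $\P_{s,x}(\tau_j<\infty)\leq3^{-j}$. On $N^1_{s,t}$, the increments of $Y$ over all sufficiently fine partitions are at most $2e^K$. In that case $\tau_j=\infty$ implies $|Y_t-Y_s|\leq j(2R+2e^K)$. Fatou's lemma gives
\[
\P_{s,x}\big(|X_t-\chi_{s,t}(x)|>j(2R+2e^K),\ N^1_{s,t}\big)\leq3^{-j},
\]
and we integrate in $x$.
\end{proof}

It remains to establish the following statement, which takes the rest of this section and the next one.

\begin{prop}\label{pmain}
Conditions \cV\ and \cTp\ imply \eqref{main}.
\end{prop}

\subsection{A dissipation inequality and the on-diagonal bound}

For a convex function $\Phi\in C^2[0,\infty)$ put $D_\Phi(a,a')=\Phi(a')-\Phi(a)-\Phi'(a)(a'-a)\geq0$.

\begin{lem}\label{ldiss}
Let $f\geq0$ be bounded and Borel, and let $\pi$ be a $\sigma$-finite measure. Put $u_v=P_{v,t}f$ and $\pi_v=\pi P_{s,v}$. Then, for $s\leq v_1<v_2\leq t$,
\[
\int\Phi(u_{v_2})\,d\pi_{v_2}-\int\Phi(u_{v_1})\,d\pi_{v_1}\geq\frac1K\int_{v_1}^{v_2}\!\!\iint D_\Phi\big(u_v(x),u_v(x+z)\big)\,\nu(dz)\,\pi_v(dx)\,dv,
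\]
provided that the integrals on the left converge.
\end{lem}

\begin{proof}
It is enough to treat a point mass $\pi$. Let $M$ be the c\`adl\`ag version of the bounded martingale $\E[f(X_t)\,|\,\mathcal F_v]$. By the strong Markov property, $M_\tau=u_\tau(X_\tau)$ a.s.\ for each stopping time $\tau\leq t$, and hence at all jump times of $X$. Apply It\^o's formula to $\Phi(M)$, and keep only those non-negative terms which come from jumps of $X$:
\[
\E\Phi(M_{v_2})-\E\Phi(M_{v_1})\geq\E\sum_{v_1<v\leq v_2,\ \Delta X_v\neq0}D_\Phi\big(M_{v-},u_v(X_{v-}+\Delta X_v)\big).
\]
Now use the compensation formula. Almost surely, $X_{v-}=X_v$ and $M_{v-}=u_v(X_v)$ for a.e.\ $v$, which gives the claim.
\end{proof}

\begin{lem}\label{lnash}
The density $p_{s,t}$ exists, and $p_{s,t}(x,y)\leq C(t-s)^{-d/\alpha}$.
\end{lem}

\begin{proof}
By \eqref{N}, $\int(1-\cos(\xi,z))\,\nu(dz)\asymp|\xi|^\alpha$. So the fractional Nash inequality takes the form
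\[
\|h\|_2^{2+2\alpha/d}\leq C\|h\|_1^{2\alpha/d}\iint(\delta_zh)^2\,\nu(dz)\,dx .
\]
In Lemma~\ref{ldiss} let $f$ be integrable and let $\pi$ be the Lebesgue measure. Then $\pi_v\asymp dx$ by \cV. The norms $n_p(v)=\|u_v\|_{L^p(\pi_v)}$ are non-decreasing in $v$ by Jensen's inequality, and $n_1(v)\leq K\|f\|_1$.

For $\Phi(a)=a^{2p}$ with $p\geq1$, the convexity of $a^p$ gives $D_\Phi(a,a')\geq((a')^p-a^p)^2$. Therefore $F=n_{2p}^{2p}$ satisfies
\[
F(v_2)-F(v_1)\geq c\,n_p(v_0)^{-2p\alpha/d}\int_{v_1}^{v_2}F(v)^{1+\alpha/d}\,dv,\qquad v_1<v_2\leq v_0 .
\]
Where $F>0$, the non-increasing function $F^{-\alpha/d}$ thus has a.e.\ derivative at most $-c\,n_p(v_0)^{-2p\alpha/d}$. It follows that
\[
n_{2p}(v_0-\tau)\leq\big(C\tau^{-d/\alpha}\big)^{1/(2p)}\,n_p(v_0),
\]
with $C$ independent of $p$. Iterate this from $v_0=t$, with $p=2^j$ and $\tau=2^{-j-1}(t-s)$, $j\geq0$. We obtain $\|P_{s,t}f\|_\infty\leq C(t-s)^{-d/\alpha}\|f\|_1$, where $\|\cdot\|_\infty$ is the essential supremum.
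\end{proof}

\subsection{Exponential tails in both directions of time}

Let $q_{s,t}\leq p_{s,t}$ be the density of $Q_{s,t}$.

\begin{lem}\label{ltail}
There exists $\eps>0$ such that $\tilde q_{s,t}(x,y)=q_{s,t}(x,y)\,e^{\eps|y-\chi_{s,t}(x)|}$ satisfies, for $0\leq s<t\leq1$,
\begin{equation}\label{qt}
\int\tilde q_{s,t}(x,y)\,dx\leq C,\qquad\int\tilde q_{s,t}(x,y)\,dy\leq C,\qquad\tilde q_{s,t}(x,y)\leq C(t-s)^{-d/\alpha}.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1.} Let $H=\{|X_t-\chi^r_{s,t}(X_s)|\geq\Lambda r\}\cap N^r_{s,t}$, where $t-s\leq r^\alpha$. For any ball $U$ of radius $R\geq r$,
\begin{equation}\label{both}
\bP_s(H,\,X_s\in U)+\bP_s(H,\,X_t\in U)\leq CR^de^{-c\Lambda}.
\end{equation}
For the first term, cover $U$ by balls of radius $r$ and use \cTp. For the second, split $H$ according to the integer part $j$ of $r^{-1}|X_t-\chi^r_{s,t}(X_s)|$. On the $j$-th part, $X_t\in U$ confines $X_s$ to a ball of radius $e^K(R+(j+1)r)$. Apply the bound for the first term and sum over $j\geq\lfloor\Lambda\rfloor$.

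\emph{Step 2.} Let $E=\{|X_t-\chi_{s,t}(X_s)|>\Lambda\}\cap N^1_{s,t}$. We show that
\begin{equation}\label{back}
\bP_s(E,\,X_t\in A)\leq Ce^{-c\Lambda}|A| .
\end{equation}
We may assume that $A$ lies in a unit ball and, by \cV, that $\Lambda$ is large. Let $n_0=\lceil\kappa\Lambda\rceil$, with a small $\kappa>0$ to be chosen. For $n\geq n_0$ put
\begin{gather*}
t_n=\max(s,t-2^{-n}),\qquad r_n=2^{-n/(2\alpha)},\\
H_n=\big\{|X_{t_{n+1}}-\chi_{t_n,t_{n+1}}(X_{t_n})|>n^{-2}\big\}\cap N^{r_n}_{t_n,t_{n+1}},\qquad N=\bigcap_{n\geq n_0}N^{r_n}_{t_n,t_{n+1}} .
\end{gather*}
By \eqref{jump}, $\bP_s(N^c,X_t\in A)\leq C2^{-n_0/2}|A|$.

By \eqref{flows}, the flows $\chi$ and $\chi^{r_n}$ differ over $[t_n,t_{n+1}]$ by at most $C2^{-n/2}$. Since $n_0$ is large, $n^{-2}\geq n^2r_n+C2^{-n/2}$. Hence \cV\ and \eqref{both} give, for every ball $U$ of radius $R\geq1$,
\begin{equation}\label{Hn}
\bP_s(H_n,\,X_{t_{n+1}}\in U)\leq CR^de^{-cn^2}.
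\end{equation}
The paths are bounded, so by the Borel--Cantelli lemma almost every path belongs to only finitely many $H_n$.

Consider a path in $E\cap N\cap\{X_t\in A\}$. We may assume that $X_{t-}=X_t$. If the path belongs to no $H_j$ with $j\geq n$, then
\[
|X_t-\chi_{t_n,t}(X_{t_n})|\leq e^K\sum_{j\geq n}j^{-2}\leq1 .
\]
In that case $X_{t_n}$ lies in a non-random ball $U_n$ of radius $2e^K$. Looking at the last $H_n$ which occurs, we find two possibilities.
\begin{itemize}
\item For some $n\geq n_0$ the event $H_n$ occurs and $X_{t_{n+1}}\in U_{n+1}$. Then $t_{n+1}>s$, so $t-t_{n+1}=2^{-n-1}$.
\item No $H_n$ occurs. Then $X_{t_{n_0}}\in U_{n_0}$, the event $N^1_{s,t_{n_0}}$ occurs, and $|X_{t_{n_0}}-\chi_{s,t_{n_0}}(X_s)|\geq e^{-K}(\Lambda-1)$. In particular $t-t_{n_0}=2^{-n_0}$.
\end{itemize}
Apply the Markov property at $t_{n+1}$, respectively at $t_{n_0}$, and use Lemma~\ref{lnash} on the remaining time interval. By \eqref{Hn} and \eqref{both},
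\[
\bP_s(E,\,X_t\in A)\leq C|A|\Big(2^{-n_0/2}+\sum_{n\geq n_0}2^{nd/\alpha}e^{-cn^2}+2^{n_0d/\alpha}e^{-c\Lambda}\Big).
\]
For small $\kappa$ this is \eqref{back}.

\emph{Step 3.} The same bound holds for $\bP_s(E,X_s\in A)$, by the mirror image of Step~2. Take $t_n=\min(t,s+2^{-n})$, and define $H_n$ and $N$ with the intervals $(t_{n+1},t_n]$. By right-continuity at $s$, on $N\cap\{X_s\in A\}$ the point $X_{t_n}$ lies in a non-random ball of bounded radius whenever no $H_j$ with $j\geq n$ occurs. By Lemma~\ref{lnash}, on $\{X_s\in A\}$ the law of $X_v$ has a density at most $C(v-s)^{-d/\alpha}|A|$. The bounds for the first terms in \eqref{jump} and \eqref{both} now give the same sum as above.

\emph{Step 4.} By Steps 2 and 3, the first two bounds in \eqref{qt} hold with some exponent $2\eps_1$. Put $v=(s+t)/2$ and $\eps=e^{-K}\eps_1$. Then
\[
\tilde q_{s,t}(x,y)\leq\int q_{s,v}(x,w)e^{\eps_1|w-\chi_{s,v}(x)|}\;q_{v,t}(w,y)e^{\eps_1|y-\chi_{v,t}(w)|}\,dw .
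\]
The Cauchy--Schwarz inequality and Lemma~\ref{lnash} give the third bound.
\end{proof}

\subsection{Summation of the expansion}

Take $s=0$, $t=1$ in \eqref{dyson}, and fix $n$, $\bs$ and $\bz$. Let $S(x,dy)$ be the kernel of the operator under the integral, and put $\Theta^zf=f(\cdot+z)$. By the right inequality in \eqref{tele},
\[
\exp\big(\eps e^{-K}|y-\Xi(x)|\big)\,S(x,dy)\leq K^n\big(\tilde Q_{0,s_1}\Theta^{z_1}\tilde Q_{s_1,s_2}\cdots\Theta^{z_n}\tilde Q_{s_n,1}\big)(x,dy),
\]
where $\tilde Q$ has the density $\tilde q$. One of the $n+1$ time intervals has length at least $1/(n+1)$. By \eqref{qt}, the corresponding factor maps $L^1$ to $L^\infty$ with norm at most $C(n+1)^{d/\alpha}$. The factors to its right are bounded in $L^1$, and those to its left are bounded in $L^\infty$. So the product has a density bounded by $C^{n+1}$, and
\[
dx\,S(x,dy)\leq C^{n+1}e^{-c|y-\Xi(x)|}\,dx\,dy .
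\]
Integrating in $\bs,\bz$ and summing over $n$, we get the upper bound in \eqref{main}.

\section{Proof of Theorem~\ref{t1}: the lower bound}\label{s4}

We need two properties of the measure $\mu$. Their proof is given in the Appendix.

\begin{prop}\label{pmu}
\begin{enumerate}
\item For some $C_0$ and every Borel function $F\geq0$,
\[
\int\frac{F(h)\,dh}{(1+|h|)^{d(1+\alpha)}}\leq C\int F(z_1+\dots+z_d)\,\1\Big\{\sum|z_i|\leq C_0\Big|\sum z_i\Big|\Big\}\,\mu^{\otimes d}(d\bz).
\]
\item $\mu^{*(d+1)}\leq C\mu^{*d}$.
\end{enumerate}
\end{prop}

\subsection{The bound near the flow}

\begin{lem}\label{lnear}
Let $\theta_v$ be a trajectory of $\chi$, and let $s\leq1/2$, $R\geq1$. Then $p_{s,1}\geq c_R>0$ a.e.\ on $B(\theta_s,R)\times B(\theta_1,R)$.
\end{lem}

\begin{proof}
In this proof the constants may depend on $R$. Take sets $A_0\subset B(\theta_s,R)$ and $A_1\subset B(\theta_1,R)$ of positive measure, and put
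\[
\rho_v(y)=\frac1{|A_0|}\int_{A_0}p_{s,v}(x,y)\,dx,\qquad u_v=\frac1{|A_1|}P_{v,1}\1_{A_1}.
\]
For each $v\in(s,1)$, the integral $\int\rho_vu_v$ is the mean of $p_{s,1}$ over $A_0\times A_1$. It suffices to bound this integral from below for one $v$.

Let $I$ be the middle third of $[s,1]$. By Lemma~\ref{lnash}, $\rho_v,u_v\leq C$ for $v\in I$. By the upper bound in \eqref{main}, Proposition~\ref{pG} and \eqref{flows}, the integral of $p_{v,v'}(x,y)$ over $\{|y-\chi_{v,v'}(x)|>\Lambda\}$, in either variable, is at most $C\Lambda^{-\alpha/2}$. Together with \cV, this allows us to choose $R_1$ such that, for $U_v=B(\theta_v,R_1)$,
\begin{equation}\label{mass}
\int_{U_v}\rho_v\geq\frac12,\qquad\int_{U_v}u_v\geq\frac1{2K}.
\end{equation}
In particular $|\{u_v\geq c_1\}\cap U_v|\geq c_1$ for $v\in I$, with some $c_1>0$.

Put $R_2=(1+2C_0)R_1$, and let $\pi$ be the Lebesgue measure on $B(\theta_s,R_3)$. By the same tail bound and \cV, for large $R_3$ we have $\pi_v\geq(2K)^{-1}dx$ on $B(\theta_v,R_2)$.

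Apply Lemma~\ref{ldiss} on $I$ with $\Phi(a)=-\log(a+\eps)$, where $0<\eps<c_1/2$. Here
\[
D_\Phi(a,a')=e^h-1-h\geq\tfrac12h_+^2,\qquad h=\log\frac{a'+\eps}{a+\eps}.
\]
The left-hand side in Lemma~\ref{ldiss} is at most $C\log(1+C/\eps)$. So for some $v\in I$ the function $w=\log(u_v+\eps)$ satisfies
\[
\int_{B(\theta_v,R_2)}\int(\delta_zw(x))_+^2\,\nu(dz)\,dx\leq C\log(1+C/\eps).
\]
Use statement 1 of Proposition~\ref{pmu} with $F(h)=(\delta_hw(x))_+^2\1_{\{|h|\leq2R_1\}}$, and split the increment over $z_1+\dots+z_d$ into $d$ steps. For $x\in U_v$, all intermediate points lie in $B(\theta_v,R_2)$. Since $\mu$ is a probability measure and $\mu\leq2\nu$, we get
\[
\int_{U_v}\int_{U_v}\big(w(x')-w(x)\big)_+^2\,dx'\,dx\leq C\log(1+C/\eps).
\]Restrict the integral to $u_v(x')\geq c_1$ and $u_v(x)\leq\eps$. This gives
\[
|\{u_v\leq\eps\}\cap U_v|\leq\frac{C\log(1+C/\eps)}{\log^2(c_1/(2\eps))}.
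\]
The right-hand side tends to zero with $\eps$. Fix $\eps$ so small that the integral of $\rho_v\leq C$ over this set is at most $1/4$. Then \eqref{mass} yields $\int\rho_vu_v\geq\eps/4$.
\end{proof}

\subsection{A rough global bound}

By \eqref{jump} and \cV, both integrals $\int q_{s,t}\,dx$ and $\int q_{s,t}\,dy$ are at least $1/(2K)$ when $t-s$ is small. By the Chapman--Kolmogorov equation they are at least $c$ for all $t-s\leq1$. In view of \eqref{qt}, we can fix $R$ such that $\hat q_{s,t}=q_{s,t}\1_{\{|y-\chi_{s,t}(x)|\leq R\}}$ satisfies
\begin{equation}\label{qhat}
\int\hat q_{s,t}(x,y)\,dx\geq c,\qquad\int\hat q_{s,t}(x,y)\,dy\geq c .
\end{equation}

\begin{lem}\label{lrough}
For all $s<t$, with $r=(t-s)^{1/\alpha}$,
\[
p_{s,t}(x,y)\geq c\,r^{-d}\exp\Big(-C\log^2\Big(2+\frac{|y-\omega_{s,t}(x)|}{r}\Big)\Big).
\]
\end{lem}

\begin{proof}
Take $s=0$, $t=1$. By \eqref{N} and compactness, $\int(\theta,e)_+\,\sigma(d\theta)\geq2\kappa>0$ for all unit vectors $e$. Hence $\sigma\{\theta:(\theta,e)\geq\kappa\}\geq\kappa$, and $\kappa\leq1/2$. Let $|h|\leq D$ and $z=\rho\theta$, where $(\theta,-h)\geq\kappa|h|$ and $\kappa D/2\leq\rho\leq\kappa D$. Then $|h+z|\leq\beta D$ with $\beta=(1-3\kappa^2/4)^{1/2}<1$. Therefore
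\begin{equation}\label{greedy}
\bar\nu\{z:|h+z|\leq\beta D\}\geq cD^{-\alpha},\qquad|h|\leq D,\quad D>2/\kappa .
\end{equation}
Choose $v_0\in(0,1/2)$ and $\beta'$ with $e^{2Kv_0}\beta<\beta'<1$. Put $v_j=2^{-j}v_0$ and $D_j=(\beta')^{-j}D_0$, with $D_0$ large. Let $\theta_v$ be a trajectory of $\chi$, let $A\subset B(\theta_1,1)$ have positive measure, and set
\[
u_v=|A|^{-1}P_{v,1}\1_A,\qquad a_j=\operatorname*{ess\,inf}_{B(\theta_{v_j},D_j)}u_{v_j}.
\]
Lemma~\ref{lnear} gives $a_0\geq c$.

For $j\geq1$, keep only the term $n=1$ in the expansion \eqref{dyson} of $P_{v_j,v_{j-1}}$, and replace $q$ by $\hat q$. Start in $B(\theta_{v_j},D_j)$. Just before the jump, the distance to the trajectory $\theta$ is at most $D=e^{Kv_0}D_j+R$. The jumps in \eqref{greedy} reduce it to at most $\beta D$. At time $v_{j-1}$ it is then at most $e^{Kv_0}\beta D+R$, which is less than $D_{j-1}$ because $D_0$ is large. By \eqref{qhat} and \eqref{greedy},
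\[
a_j\geq c\,2^{-j}D_j^{-\alpha}a_{j-1},\qquad\text{and so}\quad a_j\geq ce^{-Cj^2}.
\]
Finally, $u_0\geq Q_{0,v_j}u_{v_j}\geq ca_j$ a.e.\ on $B(\theta_0,e^{-K}(D_j-R))$. The radii grow geometrically, and $A$ and $\theta$ are arbitrary. This proves the lemma.
\end{proof}

\subsection{Completion of the proof}

Fix $0\leq i\leq n$, and put $s_0=0$, $s_{n+1}=1$. In the $n$-th term of \eqref{dyson} for $P_{0,1}$, replace the factor $Q_{s_i,s_{i+1}}$ by $P_{s_i,s_{i+1}}$. Expanding this factor by \eqref{dyson} produces every term of order at least $n$ exactly once. Hence the modified term is at most $P_{0,1}$.

Now fix $\bs$ with $s_{i+1}-s_i\geq1/(n+1)$, and fix $\bz$. By Lemma~\ref{lrough} and \eqref{flows},
\[
p_{s_i,s_{i+1}}(x',y')\geq c^{n+1}e^{-|e_i|},\qquad e_i=y'-\chi_{s_i,s_{i+1}}(x'),
\]
because $C\log^2\big(2+(n+1)^{1/\alpha}(|e_i|+C)\big)\leq|e_i|+C'(n+1)$. Replace every remaining $q$ by $\hat q$, and every $J^z$ by $K^{-1}\Theta^z$. Then all the displacements $e_j$ with $j\neq i$ are at most $R$. The left inequality in \eqref{tele} gives
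\[
|e_i|\leq e^K|y-\Xi(x)|+Cn .
\]
So the factor $p_{s_i,s_{i+1}}$ can be replaced by $c^{n+1}e^{-C|y-\Xi(x)|}$, which does not involve the intermediate points. We integrate out the factors to its left by the second bound in \eqref{qhat}, and those to its right by the first bound. The modified product is therefore at least $c^{n+1}e^{-C|y-\Xi(x)|}\,dy$ for a.e.\ $x$.

The sets $\{s_{i+1}-s_i\geq1/(n+1)\}$, $0\leq i\leq n$, cover the simplex of times. Hence
\[
(n+1)\,p_{0,1}(x,y)\geq c^{n+1}\iint e^{-C|y-\Xi^{\bs,\bz}(x)|}\,\bar\nu^{\otimes n}(d\bz)\,d\bs .
\]
Multiply by $2^{-n-1}/(n+1)$ and sum over $n$. This is the lower bound in \eqref{main}. Proposition~\ref{pmain} and Theorem~\ref{t1} are proved. \qed

\section{Proof of Theorem~\ref{t2}}\label{s5}

Take $s=0$, $t=1$, and put $e_\lambda(h)=e^{-|h|/\lambda}$.

1. Here $\Xi(x)=\omega_{0,1}(x)+\sum z_i$. Thus $G^\lambda_{0,1}(x,y)=G(y-\omega_{0,1}(x))$, where
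\[
G=\sum_{n\geq0}\frac{\lambda^n}{n!}\,\bar\nu^{*n}*e_\lambda .
\]
Let $\Gamma(h)=\mu^{*d}(B(h,1))$. Statement 1 of Proposition~\ref{pmu} gives $e_\lambda\leq C\Gamma$. Statement 2 and $\bar\nu\leq C\mu$ give $\bar\nu*\Gamma\leq C\Gamma$. Hence $G\leq C\Gamma$. Conversely, $\mu\leq2\bar\nu+\mu|_{\{|z|\leq1\}}$, so
\[
\Gamma\leq C\sum_{n\leq d}\bar\nu^{*n}*\1_{B(0,d+1)}\leq CG .
\]

2. Let $w(h)=(1+|h|)^{-d-\alpha}$. Then $e_\lambda\leq Cw$ and $\int w(h+z)\,\bar\nu(dz)\leq Cw(h)$. Moreover, $w(\chi_{v,v'}(x)-\chi_{v,v'}(x'))\asymp w(x-x')$. Move $y$ backwards along the flow, and integrate out $z_n,\dots,z_1$ in turn. The $n$-th term of \eqref{G} is then bounded by $C^{n+1}w(y-\omega_{0,1}(x))/n!$.

For the lower bound, the term $n=0$ suffices when $|y-\omega_{0,1}(x)|\leq2e^K$. Otherwise use the term $n=1$, with $z_1$ in the unit ball centred at $\chi_{1,s_1}(y)-\chi_{0,s_1}(x)$. This ball has $\bar\nu$-measure at least $c\,w(y-\omega_{0,1}(x))$. \qed

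\section{Proofs of Theorem~\ref{t3} and Theorem~\ref{t4}}\label{s6}

\subsection{Reduction to a weighted $L^2$ estimate}

The form in Theorem~\ref{t3} is regular. Its Hunt process is defined outside a properly exceptional set and has the jump kernel $k(x,z)\nu(dz)$, see \cite{FOT11}. It is conservative, because $\int(1\wedge|z|^2)k(x,z)\nu(dz)$ is bounded and the volume of balls grows polynomially \cite{GHM12}. So the process is $\nu$-like, and \cV\ holds by symmetry. In this case we take $b=b_r=0$.

In Theorem~\ref{t4} we have $k=1$. For each path of $Z$, the map $X_s\mapsto X_t$ preserves volume, so \cV\ holds again. With $r'=r/\sqrt2$,
\begin{equation}\label{heat}
\partial_rb_r=r\Delta b_r,\qquad\partial_i\partial_jb_r=\partial_ib_{r'}*\partial_j\varphi_{r'} .
\end{equation}
Hence $|\nabla^2b_r|\leq C[b]r^{-1-\alpha}$ and $|\partial_rb_r|\leq C[b]r^{-\alpha}$. Thus \eqref{br} is a drift family, with $K$ depending only on $d$, $\alpha$ and $[b]$.

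The hypotheses of both theorems are scale-invariant, so it is enough to check \cTp\ for $r=1$. Take a smooth function $\rho_s$ with $\1_{B(a,1)}\leq\rho_s\leq\1_{B(a,2)}$, and let $\rho_v$ be the density of $(\rho_s\,dx)Q_{s,v}$. We shall prove that
\begin{equation}\label{gaff}
\int e^{2|\chi_{t,s}(y)-a|}\rho_t(y)^2\,dy\leq C,\qquad 0<t-s\leq1 .
\end{equation}
If $x\in B(a,1)$ and $|y-\chi_{s,t}(x)|\geq\Lambda$, then $|\chi_{t,s}(y)-a|\geq e^{-K}\Lambda-1$. So \eqref{gaff} and the Cauchy--Schwarz inequality give \cTp.

\subsection{Proof of the weighted estimate}

Let $\cE^1$ be the form $\cE$ with the integration restricted to $|z|\leq1$. For $h\in H^{\alpha/2}$ we have, in the weak sense,
\begin{equation}\label{fw}
\frac d{dv}\int\rho_vh=-\int(b,\nabla\rho_v)\,h-\cE^1(\rho_v,h)-\int\varkappa\rho_vh,\qquad\varkappa(x)=\int k(x,z)\,\bar\nu(dz).
\end{equation}
In the case of Theorem~\ref{t3}, the operator $J=\int J^z\bar\nu(dz)$ is bounded in $L^2$, and \eqref{dyson} gives $P_t=Q_t+\int_0^tQ_vJP_{t-v}\,dv$. Thus the generators of $Q$ and $P$ differ by $J$, and $Q$ is the semigroup of the form $\cE^1(f,h)+\int\varkappa fh$. In the case of Theorem~\ref{t4}, $Q$ corresponds to the SDE with the jumps larger than $1$ removed, killed at the constant rate $\varkappa$. Its flow preserves volume and has bounded derivatives. Hence $\rho_v$ is bounded in every $H^m$, and \eqref{fw} is its forward equation.

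For $M\geq1$ put
\[
\psi_v(x)=M\tanh\big(\langle\chi_{v,s}(x)-a\rangle/M\big),\qquad f=e^{\psi_v}\rho_v .
\]
Then $\partial_v\psi+(b_1,\nabla\psi)=0$. Also $|\nabla\psi|+|\nabla^2\psi|\leq C$ uniformly in $M$, since $\nabla b_1$ and $\nabla^2b_1$ are bounded by $C$. From \eqref{fw} and $\operatorname{div}b=0$,
\[
\frac12\frac d{dv}\|f\|_2^2\leq\int(b-b_1,\nabla\psi)f^2-\cE^1(e^{-\psi}f,e^\psi f).
\]
The identity
\[
\delta_z(e^{-\psi}f)\,\delta_z(e^\psi f)=(\delta_zf)^2-2f\,f(\cdot+z)\,(\cosh\delta_z\psi-1)
\]
shows that $\cE^1(e^{-\psi}f,e^\psi f)\geq\cE^1(f,f)-C\|f\|_2^2$.

To estimate the drift term, put $F=f^2\nabla\psi$ and $W=\|f\|_2\big(\|f\|_2+\cE^1(f,f)^{1/2}\big)$. By Plancherel's theorem,
\[
\|\delta_hF\|_1\leq C(|h|\wedge1)\|f\|_2^2+C\|f\|_2\|\delta_hf\|_2\leq C|h|^{\alpha/2}W .
\]
Since $\nabla\varphi_r$ has mean zero, $\|\nabla\varphi_r*F\|_1\leq Cr^{\alpha/2-1}W$. Now \eqref{heat} yields
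\[
\Big|\int(b-b_1,F)\Big|\leq\int_0^1r\,\Big|\int(\Delta b_r,F)\Big|\,dr\leq C[b]\,W\int_0^1r^{-\alpha/2}\,dr\leq\cE^1(f,f)+C\|f\|_2^2 .
\]
The integral in $r$ converges because $\alpha<2$. Thus $\frac d{dv}\|f\|_2^2\leq C\|f\|_2^2$. Letting $M\to\infty$, we obtain \eqref{gaff}.

By Proposition~\ref{pmain}, the estimate \eqref{main} holds in both cases. In the setting of Theorem~\ref{t3}, statement~1 of Theorem~\ref{t2} gives
\[
p_t(x,y)\asymp t^{-d/\alpha}\mu^{*d}\big(B(t^{-1/\alpha}(y-x),1)\big).
\]
The same relation with $k=1$ holds for $g_t(y-x)$, which proves Theorem~\ref{t3}. In Theorem~\ref{t4}, the claim for rotationally invariant noise follows from statement~2 of Theorem~\ref{t2}.

\subsection{The H\"older estimate}

It suffices to prove \eqref{hol} for bounded Lipschitz $f$. Fix $\beta<\alpha/2$, put $u_v=P_{v,t}f$, and let
\[
H=\sup_{v<t}\ \sup_{x\neq x'}\ (t-v)^{\beta/\alpha}\,\frac{|u_v(x)-u_v(x')|}{|x-x'|^\beta}.
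\]
This is finite, since $b$ is Lipschitz. Let $\rho=|x-x'|$. If $\rho^\alpha>(t-v)/2$, the expression under the supremum is at most $4\|f\|_\infty$.

Otherwise put $v'=v+\rho^\alpha$. The process is Feller, so \eqref{main} holds for every starting point. By the term $n=0$ of the lower bound, the laws $P_{v,v'}(x,\cdot)$ and $P_{v,v'}(x',\cdot)$ have a coupling $(\xi,\xi')$ with $\P(\xi=\xi')\geq c$. By Proposition~\ref{pG}, $\E|\xi-\xi'|^{\alpha/2}\leq C\rho^{\alpha/2}$. Since $u_v(x)-u_v(x')=\E[u_{v'}(\xi)-u_{v'}(\xi')]$, H\"older's inequality bounds the expression under the supremum by
\[
2^{\beta/\alpha}C^{2\beta/\alpha}(1-c)^{1-2\beta/\alpha}H .
\]
For small $\beta$ this is at most $(1-c/2)H$. Hence $H\leq4\|f\|_\infty$. \qed

\section{Proof of Theorem~\ref{t5}}\label{s7}

Here the constants may also depend on $T$. A solution of the martingale problem is a semimartingale with the characteristics prescribed by \eqref{L}, see \cite[Th.~II.2.42]{JS03}. In particular, it is $\nu$-like. We take $s=0$ and write $P_t=P_{0,t}$, $Q_t=Q_{0,t}$.

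\subsection{Condition (T)}

We have $|b-b_r|\leq Cr^\gamma$ and $|\nabla b_r|\leq Cr^{\gamma-1}$. Since $\gamma>1-\alpha$, the fields $b_r$ form a drift family. Put $S_v=X_v-x-\int_0^vb(X_w)\,dw$ and $r=t^{1/\alpha}$. By symmetry of the jump kernel, $S$ with its jumps larger than $\Lambda r$ removed is a martingale. Doob's inequality gives $\P_x(\sup_{v\leq t}|S_v|>\Lambda r)\leq C\Lambda^{-\alpha}$. By Gronwall's inequality,
\[
|X_t-\omega_{0,t}(x)|\leq C\Big(\sup_{v\leq t}|S_v|+tr^\gamma\Big)\leq C\Big(\sup_{v\leq t}|S_v|+r\Big),
\]
and \cT\ follows. If $\alpha\geq1$ or $b=0$, then $t\|b\|_\infty\leq Cr$, so \cT\ also holds for the zero drift family.

By Theorems~\ref{t1} and~\ref{t2}, it remains to prove \cV.

\subsection{Condition (V)}

Put $m_t=\int P_t(x,\cdot)\,dx$. By the Chapman--Kolmogorov equation, it is enough to show that $m_t\asymp dx$ for $t\leq T_0$, with some small $T_0\leq1/2$. Define
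\[
n_\eps=\sup_{t\leq T_0,\ y\in\rd}\eps^{-d}\,m_t(B(y,\eps)).
\]
This quantity is finite. Indeed, for $w_a(x)=e^{-\langle x-a\rangle}$ It\^o's formula gives $Q_tw_a\leq e^{Ct}w_a$, while $J^zw_a\leq Kw_{a-z}$. So \eqref{dyson} yields $\int P_tw_a\,dx\leq C$ for $t\leq1$.

\emph{The frozen kernel.} Choose $\zeta\in(0,1/\alpha)$ with $\zeta\gamma>1/\alpha-1$, which is possible because $\alpha+\gamma>1$. Fix $y$. For $\tau\in(0,1]$ let $h_\tau$ be the probability density with the Fourier transform
\[
\hat h_\tau(\xi)=\exp\Big(-\int_0^\tau\int_{|z|\leq v^\zeta}\big(1-\cos(\xi,z)\big)\,k(y,z)\,\nu(dz)\,dv\Big),
\]
and put $\ell=\tau^{1/\alpha}\leq\tau^\zeta$. Write $h_\tau=h'*h''$, where $h'$ corresponds to the part $v>\tau/2$, $|z|\leq(\tau/2)^{1/\alpha}$ of the exponent. After rescaling by $\ell$, the densities $h'$ form a bounded set in the Schwartz space. Indeed, the rescaled exponent is at least $c|\xi|^\alpha-C$, and each of its derivatives is at most $C(1+|\xi|)$. The probability measure $h''$ has second moment at most $C\tau^{2\zeta}$. Therefore the function
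\[
H_\tau=h''*\big[\ell^{-d}(1+|\cdot|/\ell)^{-d-2}\big]
\]
satisfies
\begin{equation}\label{H}
|\nabla^jh_\tau|\leq C\ell^{-j}H_\tau\quad(j\leq2),\qquad\int(|x|+\ell)^\beta H_\tau(x)\,dx\leq C\tau^{\zeta\beta}\quad(0\leq\beta\leq1).
\end{equation}
It changes by at most a constant factor under shifts of length $\ell$. Since $\hat h_\tau(\xi)\geq e^{-C\tau|\xi|^\alpha}$, we have $h_\tau(0)\geq c\ell^{-d}$. Together with \eqref{H}, these two bounds give
\begin{equation}\label{hb}
c\ell^{-d}\1_{B(0,c\ell)}\leq h_\tau\leq C\ell^{-d},\qquad\int_{|x|>\Lambda\ell}h_\tau(x)\,dx\leq C\Lambda^{-\alpha}.
\end{equation}

\emph{The test function.} Let $t\leq T_0$ and $\eps^\alpha\leq T_0$. By Peano's theorem there is a solution of $\dot\theta_v=b(\theta_v)$ with $\theta_t=y$. Put
\[
U(v,x)=h_\tau(x-\theta_v),\qquad\tau=t-v+\eps^\alpha .
\]
Then $(\partial_v+L)U$ is the sum of three terms. The first is $(b(x)-b(\theta_v),\nabla U)$. The second is the contribution of the jumps $|z|\leq\tau^\zeta$, taken with the coefficient $k(x,z)-k(y,z)$. The third is the contribution of the jumps $|z|>\tau^\zeta$. Since $|x-y|\leq|x-\theta_v|+K\tau$, we get $|(\partial_v+L)U(v,x)|\leq CW_\tau(x-\theta_v)$, where
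\begin{align*}
W_\tau(x)={}&\frac{(|x|+\ell)^\gamma}{\ell}H_\tau(x)+(|x|+\ell+\tau)^\eta\Big(\frac{H_\tau(x)}{\tau}+\int_{\ell<|z|\leq\tau^\zeta}H_\tau(x+z)\,\nu(dz)\Big)\\
&+\int_{|z|>\tau^\zeta}\big(H_\tau(x)+H_\tau(x+z)\big)\,\nu(dz).
\end{align*}
By \eqref{H} and the choice of $\zeta$, for some $\kappa>0$,
\[
\int W_\tau\,dx\leq C\big(\tau^{\zeta\gamma-1/\alpha}+\tau^{\zeta\eta-1}+\tau^{\eta-1}+\tau^{-\zeta\alpha}\big)\leq C\tau^{\kappa-1}.
\]
The function $W_\tau$ changes by at most a constant factor under shifts of length $\eps\leq\ell$. Hence $\int W_\tau(x-\theta_v)\,m_v(dx)\leq Cn_\eps\tau^{\kappa-1}$.

Apply the martingale property to $U$ and integrate over the starting point. Since $\int U(0,x)\,dx=1$, we obtain
\begin{equation}\label{test}
\Big|\int h_{\eps^\alpha}(x-y)\,m_t(dx)-1\Big|\leq CT_0^\kappa\,n_\eps,
\end{equation}
with $C$ independent of $y$, $t$, $\eps$ and $T_0$.

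By the lower bound in \eqref{hb} and a covering argument, \eqref{test} implies $n_\eps\leq C+CT_0^\kappa n_\eps$. For small $T_0$ this gives $n_\eps\leq2C$ for all small $\eps$. So $m_t$ has a density bounded by a constant which does not depend on $T_0$. Decreasing $T_0$ once more, we make the integral in \eqref{test} at least $1/2$. By the tail bound in \eqref{hb}, for a large fixed $\Lambda$ the region $|x-y|>\Lambda\eps$ contributes at most $1/4$ to it. The upper bound in \eqref{hb} then gives $m_t(B(y,\Lambda\eps))\geq c\eps^d$ for all $y$ and all small $\eps$. Hence $m_t\geq c\,dx$, and \cV\ is proved. \qed

\section*{Appendix: Proof of Proposition~\ref{pmu}}

Let $f(\rho)=\alpha(1+\rho)^{-1-\alpha}$. Thus $\mu$ is the law of $\rho\theta$, where $\rho$ has the density $f$ on $(0,\infty)$ and $\theta$ is independent with law $\sigma$.

1. By \eqref{N}, the origin is an interior point of the convex hull of finitely many points of the support of $\sigma$. Hence there are $m$, $C_0$ and a set of tuples $(\theta_1,\dots,\theta_m)$ of positive $\sigma^{\otimes m}$-measure whose convex hulls contain $B(0,1/C_0)$. Fix such a tuple.

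Every $h$ can be written as $\sum\rho_i\theta_i$ with $\rho_i\geq0$ and $\sum\rho_i\leq C_0|h|$. The minimum of $\sum\rho_i$ over such representations is attained at a vertex of the feasible set. There, the vectors $\theta_i$ with $\rho_i>0$ are linearly independent. For a.e.\ $h$, their indices form a set $I$ of exactly $d$ elements. The determinant of these unit vectors is at most $1$ in absolute value. So the law of $\sum_{i\in I}\rho_i\theta_i$, restricted to $\sum_{i\in I}\rho_i\leq C_0|\sum_{i\in I}\rho_i\theta_i|$, has density at least $f(C_0|h|)^d$ at $h$. Sum over the $\binom md$ sets $I$ and integrate over the tuples. This gives statement 1.

2. Fix unit vectors $\theta_0,\dots,\theta_d$ and a non-trivial relation $\sum a_i\theta_i=0$. The sets
\[
E_j=\{\rho:\ \rho_j|a_i|\leq\rho_i|a_j|\text{ for all }i\},\qquad a_j\neq0,
\]
cover $(0,\infty)^{d+1}$. On $E_j$ put $\rho_i'=\rho_i-\rho_ja_i/a_j$ for $i\neq j$. Then
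\[
0\leq\rho_i'\leq2\rho_i,\qquad\sum_{i\neq j}\rho_i'\theta_i=\sum_i\rho_i\theta_i,\qquad f(\rho_i)\leq2^{1+\alpha}f(\rho_i').
\]
For fixed $\rho_j$, this change of variables is a translation. Hence, for $F\geq0$,
\[
\int_{E_j}F\Big(\sum_i\rho_i\theta_i\Big)\prod_if(\rho_i)\,d\rho_i\leq2^{d(1+\alpha)}\int_{(0,\infty)^d}F\Big(\sum_{i\neq j}\rho_i'\theta_i\Big)\prod_{i\neq j}f(\rho_i')\,d\rho_i' .
\]
Sum over $j$ and integrate over the directions. We obtain $\mu^{*(d+1)}\leq(d+1)2^{d(1+\alpha)}\mu^{*d}$. \qed

\begin{thebibliography}{NNSW24}\small

\bibitem[BGK09]{BGK09} M.~T. Barlow, A. Grigor'yan, T. Kumagai. Heat kernel upper bounds for jump processes and the first exit time. \emph{J. Reine Angew. Math.} 626 (2009).

\bibitem[BP09]{BP09} R.~F. Bass, E. Perkins. A new technique for proving uniqueness for martingale problems. \emph{Ast\'erisque} 327 (2009).

\bibitem[BKS20]{BKS20} K. Bogdan, V. Knopova, P. Sztonyk. Heat kernel of anisotropic nonlocal operators. \emph{Doc. Math.} 25 (2020).

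\bibitem[CV10]{CV10} L. Caffarelli, A. Vasseur. Drift diffusion equations with fractional diffusion and the quasi-geostrophic equation. \emph{Ann. of Math.} 171 (2010).

\bibitem[CKS87]{CKS87} E. Carlen, S. Kusuoka, D. Stroock. Upper bounds for symmetric Markov transition functions. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 23 (1987).

\bibitem[CK03]{CK03} Z.-Q. Chen, T. Kumagai. Heat kernel estimates for stable-like processes on $d$-sets. \emph{Stochastic Process. Appl.} 108 (2003).

\bibitem[CZ16]{CZ16} Z.-Q. Chen, X. Zhang. Heat kernels and analyticity of non-symmetric jump diffusion semigroups. \emph{Probab. Theory Related Fields} 165 (2016).

\bibitem[CW09]{CW09} P. Constantin, J. Wu. H\"older continuity of solutions of supercritical dissipative hydrodynamic transport equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 26 (2009).

\bibitem[EK86]{EK86} S. Ethier, T. Kurtz. \emph{Markov Processes: Characterization and Convergence.} Wiley, 1986.

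\bibitem[FZ26]{FZ26} J. Feng, G. Zhao. Diffusions with critical divergence-free drifts: Varadhan asymptotics and path-law singularity. arXiv:2610.06341.

\bibitem[FOT11]{FOT11} M. Fukushima, Y. Oshima, M. Takeda. \emph{Dirichlet Forms and Symmetric Markov Processes.} 2nd ed., de Gruyter, 2011.

\bibitem[Gr97]{Gr97} A. Grigor'yan. Gaussian upper bounds for the heat kernel on arbitrary manifolds. \emph{J. Differential Geom.} 45 (1997).

\bibitem[GHM12]{GHM12} A. Grigor'yan, X. Huang, J. Masamune. On stochastic completeness of jump processes. \emph{Math. Z.} 271 (2012).

\bibitem[JS03]{JS03} J. Jacod, A.~N. Shiryaev. \emph{Limit Theorems for Stochastic Processes.} 2nd ed., Springer, 2003.

\bibitem[J11]{J11} T. Jakubowski. Fractional Laplacian with singular drift. \emph{Studia Math.} 207 (2011).

\bibitem[KKK22]{KKK22} M. Kassmann, K.-Y. Kim, T. Kumagai. Heat kernel bounds for nonlocal operators with singular kernels. \emph{J. Math. Pures Appl.} 164 (2022).

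\bibitem[KK17]{KK17} V. Knopova, A. Kulik. Intrinsic compound kernel estimates for the transition probability density of L\'evy-type processes and their applications. \emph{Probab. Math. Statist.} 37 (2017).

\bibitem[KK18]{KK18} V. Knopova, A. Kulik. Parametrix construction of the transition probability density of the solution to an SDE driven by $\alpha$-stable noise. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 54 (2018).

\bibitem[KKS21]{KKS21} V. Knopova, A. Kulik, R.~L. Schilling. Construction and heat kernel estimates of general stable-like Markov processes. \emph{Dissertationes Math.} 569 (2021); arXiv:2005.08491.

\bibitem[KR18]{KR18} T. Kulczycki, M. Ryznar. Transition density estimates for diagonal systems of SDEs driven by cylindrical $\alpha$-stable processes. \emph{ALEA} 15 (2018).

\bibitem[Ku19]{Ku19} A. Kulik. On weak uniqueness and distributional properties of a solution to an SDE with $\alpha$-stable noise. \emph{Stochastic Process. Appl.} 129 (2019); arXiv:1511.00106.

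\bibitem[MM13]{MM13} Y. Maekawa, H. Miura. Upper bounds for fundamental solutions to non-local diffusion equations with divergence free drift. \emph{J. Funct. Anal.} 264 (2013).

\bibitem[MZ22]{MZ22} S. Menozzi, X. Zhang. Heat kernel of supercritical nonlocal operators with unbounded drifts. \emph{J. \'Ec. polytech. Math.} 9 (2022); arXiv:2012.14775.

\bibitem[Mo64]{Mo64} J. Moser. A Harnack inequality for parabolic differential equations. \emph{Comm. Pure Appl. Math.} 17 (1964).

\bibitem[Na58]{Na58} J. Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.} 80 (1958).

\bibitem[NNSW24]{NNSW24} Q.-H. Nguyen, S. Nowak, Y. Sire, M. Weidner. Potential theory for nonlocal drift-diffusion equations. \emph{Arch. Ration. Mech. Anal.} 248 (2024).

\bibitem[Os87]{Os87} H. Osada. Diffusion processes with generators of generalized divergence form. \emph{J. Math. Kyoto Univ.} 27 (1987).

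\bibitem[PT69]{PT69} W.~E. Pruitt, S.~J. Taylor. The potential kernel and hitting probabilities for the general stable process in $\mathbb R^N$. \emph{Trans. Amer. Math. Soc.} 146 (1969).

\bibitem[W07]{W07} T. Watanabe. Asymptotic estimates of multi-dimensional stable densities and their applications. \emph{Trans. Amer. Math. Soc.} 359 (2007).

\bibitem[Xu13]{Xu13} F. Xu. A class of singular symmetric Markov processes. \emph{Potential Anal.} 38 (2013).

\end{thebibliography}

\end{document}
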